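\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,fullpage,algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\tO}{\tilde{O}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\SV}{\mathsf{SV}}
\newcommand{\ee}{\mathbf{e}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\clip}{clip}
\DeclareMathOperator{\Dec}{Dec}
\DeclareMathOperator{\KL}{KL}

\begin{document}
\title{Near-Optimal Adversarially Robust $L_p$ Estimation via Random Phases}
\author{Claude}
\date{Autonomous unpublished manuscript}
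\maketitle

\begin{abstract}
An adversarially robust streaming algorithm must stay accurate when each update is chosen after seeing its earlier outputs. In 2024, Woodruff and Zhou gave a robust $(1+\eps)$-approximation to the $L_p$ norm on turnstile streams for $p\in[1,2]$, in space polynomial in the stream length. Work in 2026 reduced the space to $\poly(1/\eps,\log n)$ for $p\in[0,2]$, and to $\tO(1/\eps^2)$ for $p=2$. We achieve $\tO(1/\eps^2)$ bits for every $p\in[0,2]$, which is optimal up to logarithmic factors even for oblivious streams. For every $p>2$, we give a robust $(1+\eps)$-approximation in $n^{1-2/p}\poly(1/\eps,\log n)$ bits, so the exponent of $n$ is optimal. We then derive robust $L_p$-heavy hitter algorithms that match CountSketch up to logarithmic factors. Finally, we show that every $s$-bit linear sketch for an estimation problem can be turned into a robust algorithm that uses $\tO(s^3)$ bits and has the same approximation guarantee.
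\end{abstract}

\section{Introduction}
The output of an algorithm that watches a large dataset often affects the data that arrives next. A network operator reroutes traffic after reading a load estimate, and an attacker probes a detector before trying to evade it. Such feedback makes the input depend on the random choices of the algorithm, and the usual analysis of randomized algorithms then says nothing. This paper concerns the amount of memory needed to restore the guarantees.

\paragraph{The streaming model of computation.}
A \emph{turnstile} stream is a sequence of $m$ updates $(j,\Delta)$, each of which adds a positive or negative integer $\Delta$ to coordinate $j$ of a vector $x\in\Z^n$ that starts at zero. The basic statistics of $x$ are the moments $F_p(x)=\|x\|_p^p=\sum_j|x_j|^p$ and the support size $F_0(x)$. When the stream is \emph{oblivious}, meaning fixed in advance, their complexity is well understood. For $p\in[0,2]$ and $\eps\ge n^{-1/2}$, a $(1+\eps)$-approximation takes $\tilde\Theta(1/\eps^2)$ bits~\cite{AMS99,Woo04,Ind06,KNW10a,KNW10b}. For $p>2$ and constant $\eps$, it takes $\tilde\Theta(n^{1-2/p})$ bits~\cite{CKS03,BJKS04,IW05}.

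\paragraph{Adversarially robust streaming model.}
In the model of~\cite{BJWY22}, the algorithm plays $m$ rounds against a computationally unbounded adversary. Each round has two steps:
\begin{enumerate}
\item The adversary picks an update, knowing all earlier outputs but not the memory of the algorithm.
\item The algorithm processes the update, possibly using fresh random bits, and publishes an answer.
\end{enumerate}
The algorithm is \emph{robust} if, against every adversary, all $m$ answers are correct with high probability.

\paragraph{Turnstile streams.}
Without deletions, $\tO(1/\eps^2)$ bits suffice for robust $F_p$ estimation with $p\le2$~\cite{WZ21}. With deletions, a fixed linear sketch can be broken~\cite{HW13,GLW25}, and for several years the known space bounds were polynomial in $m$. For constant $\eps$, differential privacy gave $\tO(\sqrt m)$ bits~\cite{HKM20} and the dense-sparse tradeoff gave $\tO(m^{p/(2p+1)})$ bits for $p\in[1,2]$~\cite{BEO22}. The main theorem of Woodruff and Zhou~\cite{WZ24} gives, for the same range of $p$, the bound
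\[m^c\cdot\poly(1/\eps,\log(nm)),\qquad c=\frac{24p^2-23p+4}{(4p-3)(12p+3)}.\]

Three recent papers went much further. Gribelyuk, Lin, Woodruff, Yu, and Zhou~\cite{GLW26a} estimated $F_2$ in $\poly(1/\eps,\log n)$ bits. For $p>2$ and any constant $C>1$, their results give a $2^{O(C)}$-approximation in $\tO(n^{1-2/p+1/C})$ bits. The same authors~\cite{GLW26b} extended the $\poly(1/\eps,\log n)$ bound to all $p\in[0,2]$. Gribelyuk, Lin, Lyu, Majid, Woodruff, Yu, and Zhou~\cite{GLL26} then reached $\tO(1/\eps^2)$ bits for $F_2$, using a new mechanism for adaptive data analysis. Thus $p=2$ is the one moment for which we know of matching robust and oblivious bounds. This leaves the following question:
\begin{quote}
Does robustness on turnstile streams cost more than logarithmic factors for the other frequency moments, and how much can it cost for a general estimation problem?
\end{quote}

\subsection{Our Contributions}
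Throughout, $p$ is a constant, the quantities $m$, $|\Delta|$, and $1/\eps$ are at most $\poly(n)$, and $\tO$ hides $\polylog(n)$ factors. Stored random bits count toward the space. We use no random oracle and no cryptographic assumption.

\paragraph{Moment estimation.}
Our main result covers all frequency moments.

\begin{theorem}\label{thm:main}
Let $p\ge0$ and $\eps\in(0,1)$. There is a robust turnstile algorithm that outputs, at all times, a value $\widehat F$ with $|\widehat F-F_p(x)|\le\eps F_p(x)$. It runs in polynomial time and uses
\begin{enumerate}
\item $\frac{1}{\eps^2}\cdot\polylog(n)$ bits of space if $p\in[0,2]$;
\item $n^{1-2/p}\cdot\poly(1/\eps,\log n)$ bits of space if $p>2$.
\end{enumerate}
\end{theorem}

For $p>0$, the same bounds hold for the $L_p$ norm after rescaling $\eps$. The comparison with the best earlier results is as follows.
\begin{center}
\renewcommand{\arraystretch}{1.25}
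\begin{tabular}{c|l|l}
Range & Best previous robust bound & Theorem~\ref{thm:main}\\\hline
$0\le p<2$ & $\poly(1/\eps,\log n)$~\cite{GLW26b} & $\tO(1/\eps^2)$\\
$p=2$ & $\tO(1/\eps^2)$~\cite{GLL26} & $\tO(1/\eps^2)$\\
$p>2$ & $\tO(n^{1-2/p+1/C})$, factor $2^{O(C)}$~\cite{GLW26a} & $\tO(n^{1-2/p}/\eps^{O(p)})$, factor $1+\eps$
\end{tabular}
\end{center}
By the oblivious lower bounds, the first part is optimal up to logarithmic factors for $\eps\ge n^{-1/2}$. It settles the whole range $p\in[1,2]$ of~\cite{WZ24}, as well as distinct elements. The second part is optimal up to logarithmic factors for $\eps\ge1/\polylog(n)$. For smaller $\eps$ it does not match the oblivious bound $\tO(n^{1-2/p}/\eps^2)$, and we leave that gap open.

\paragraph{Heavy hitters.}
The $\eps$-$L_p$-heavy hitters problem asks for a list that contains every $j$ with $|x_j|\ge\eps\|x\|_p$ and no $j$ with $|x_j|<\frac\eps2\|x\|_p$. The list is empty when $x=0$.

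\begin{theorem}\label{thm:hh}
There is a robust turnstile algorithm for $\eps$-$L_p$-heavy hitters that uses $\tO(1/\eps^p)$ bits if $p\in(0,2]$, and $\tO(n^{1-2/p}/\eps^2)$ bits if $p>2$.
\end{theorem}

These are the bounds of CountSketch on oblivious streams. The earlier robust bounds were $\tO(\eps^{-2.5}m^{(2p-2)/(4p-3)})$ for $p\in[1,2]$~\cite{WZ24} and $\poly(1/\eps,\log n)$ for $p\le2$~\cite{GLW26a}. The case $p=2$ can also be derived from the $F_2$ algorithm of~\cite{GLL26}.

\paragraph{General linear sketches.}
Our last result does not depend on the function being estimated.

\begin{definition}[Estimation problem, linear sketch]\label{def:sketch}
An \emph{estimation problem} assigns to each possible frequency vector $x$ an interval $I(x)\subseteq\{1,\ldots,W\}$ of correct answers, where $W\le\poly(n)$. A \emph{linear sketch of size $s$} for it, where $\log n\le s\le\poly(n)$, consists of an abelian group $G$ with $|G|\le2^s$ and, for each seed $\omega\in\{0,1\}^s$, a homomorphism $A_\omega:\Z^n\to G$ and a decoder $\Dec_\omega:G\to\{1,\ldots,W\}$. We require $\Pr_\omega[\Dec_\omega(A_\omega x)\in I(x)]\ge2/3$ for each $x$. We also require that $O(s)$ bits of workspace suffice to compute in $G$, enumerate $G$, evaluate $A_\omega$ on a standard basis vector, and decode.
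\end{definition}

Multiplicative approximation, additive approximation, and promise decision problems take this form once the answers are discretized. A sketch with bounded integer counters has $G=\Z_M^r$.

\begin{theorem}\label{thm:general}
Every estimation problem with a linear sketch of size $s$ has a robust turnstile algorithm that uses $s^3\cdot\polylog(n)$ bits of space.
\end{theorem}

The closest earlier result is the weak equivalence theorem of~\cite{GLW26b}. It applies to norms, and turns an $s$-bit sketch with approximation $D$ into a robust algorithm with approximation $O(sD)$ and space $\poly(s,\log n)$. Theorem~\ref{thm:general} needs no norm structure and loses nothing in the approximation. Their algorithm is allowed read-only advice. With advice, our conditions on the seed and the workspace can be dropped, since Newman's argument~\cite{New91} shortens the seed and the maps can be tabulated. The running time in Theorem~\ref{thm:general} is exponential in $s+\polylog(n)$.

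\subsection{Technical Overview}
We build on the estimator-corrector-learner framework of~\cite{GLW26a}. A sketch that has seen the whole stream must be consulted rarely, or the adversary will learn it. A freshly drawn sketch is safe, but has missed the past. So the fresh sketch works with a guess about the past, and the old sketch speaks only when the guess leads to a wrong answer. Each such correction improves the guess, which limits their number. The fresh sketch is protected in the same way by still younger ones. For $F_2$ the guess is a vector. For $p<2$, \cite{GLW26b} keeps it implicitly in a Hilbert space and updates it by kernel regression.

\paragraph{Random phases.}
We make the guess a single complex number for each random seed. If $a$ has independent $p$-stable entries, then $\E[\exp(\sqrt{-1}\langle a,x\rangle)]=\exp(-F_p(x))$. This identity underlies the cosine estimator of~\cite{KNW10a} and random Fourier features~\cite{RR07}. For a fixed $a$, the past is a point on the unit circle, and an update rotates it. Each of $O(\log m)$ levels keeps a guess for this point inside the unit disk, and we measure progress by the mean squared distance between the guesses of adjacent levels.

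An update rotates all guesses together, so it preserves these distances. A correction applies one contraction of the disk to \emph{all} younger levels. It reduces the distance where the error was found and increases none of the others. Hence each sketch issues only $\tO(1/\eps^2)$ corrections in its lifetime. Keeping younger levels alive across corrections is also the aim of the rescaling step in the $F_2$ algorithm of~\cite{GLL26}. In our representation, deciding whether to correct amounts to testing the mean of a bounded function of the seed, and the mechanism of~\cite{GLL26} lets us do this with $\tO(1/\eps^2)$ seeds.

\paragraph{Large moments.}
There are no $p$-stable laws for $p>2$. However, the argument above does not need the phase to be linear in $x$. It is enough to split the stream into $O(\log m)$ dyadic pieces, compute a phase from each piece by any streaming algorithm, and multiply the phases. Using precision sampling~\cite{AKO11}, we decode a sketch of each piece into one integer, in such a way that the sum of the integers is large with probability proportional to $F_p(x)$. The large sketch is then part of the cost of a seed, and the number of seeds is only $\poly(1/\eps,\log n)$.

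This works provided that no piece has a much larger norm than $x$, which deletions could violate. We therefore run one estimator for each scale $R$, and query it only after the estimator for $2R$ has certified that $F_p(x)\le R$. We cut the stream only at these queries. Each piece is then a difference of two vectors of moment at most $R$, whatever happened in between.

\paragraph{General sketches.}
For an arbitrary linear sketch, the guess for a seed is a probability distribution over the states of the sketch. An update translates all these distributions by the same group element, which preserves relative entropy. Corrections are multiplicative weight updates, as in~\cite{HR10}. Every level learns a distribution on the same $2^s$ states, so the complexity of the guess does not grow with the depth of the recursion.

\subsection{Preliminaries}
Let $U=\poly(n)$ be a known bound on the sum of the magnitudes of all updates. ``With high probability'' means with probability $1-n^{-c}$ for any desired constant $c$. Hidden constants may depend on $p$. We write $\ee(\theta)=\exp(2\pi\sqrt{-1}\,\theta)$ and $(a)_+=\max(a,0)$. We write $\Pi$ for the nearest-point projection of $\mathbb C$ onto the closed unit disk. It is $1$-Lipschitz and commutes with rotations.

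\paragraph{Dyadic pieces.}
Our subroutines see every update, but are queried only at some adaptively chosen times. Each subroutine numbers its own queries $1,\ldots,T$, where $T<2^H$ and $H=O(\log n)$, and regards the start of the stream as query $0$. Let $x^{(t)}$ be the frequency vector at query $t$. Put $t_i=2^i\lfloor t/2^i\rfloor$ for $0\le i\le H$, and define
\begin{equation}\label{eq:dyadic}
y_i(t)=x^{(t_{i-1})}-x^{(t_i)}\quad(1\le i\le H),\qquad\text{so that}\qquad x^{(t)}=\sum_{i=1}^Hy_i(t).
\end{equation}
A \emph{level-$i$ block} is a maximal set of queries with the same $t_i$. For $i\ge1$, its two halves are level-$(i-1)$ blocks. On the first half, $y_i(t)=0$. On the second half, $y_i(t)$ is the sum of the updates between queries $t_i$ and $t_i+2^{i-1}$.

\paragraph{Tools.}
An algorithm is \emph{$(\kappa,\delta)$-private} if, for any two datasets differing in one element, its output distributions $P,P'$ satisfy $P(E)\le e^\kappa P'(E)+\delta$ for all events $E$. For an interactive algorithm, this must hold for the transcript against every analyst. A query has \emph{sensitivity} $\sigma$ if changing one element changes its value by at most $\sigma$.

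\begin{theorem}[Sparse vector, {\cite[Section 3.6]{DR14}}]\label{thm:sv}
For $\kappa,\delta,\beta\in(0,1/2)$ and integers $B,Q\ge1$, there is a $(\kappa,\delta)$-private algorithm $\SV$ that receives up to $Q$ adaptive real-valued queries of sensitivity $\sigma$, answers each with $\top$ or $\bot$, and stops after its $B$-th $\top$. With probability $1-\beta$, all queries answered $\top$ have value at least $-\xi$ and all queries answered $\bot$ have value at most $\xi$, where
\[\xi=O\left(\frac{\sigma}{\kappa}\sqrt{B\log(1/\delta)}\,\log\frac{QB}{\beta}\right).\]
The algorithm compares each value, plus Laplace noise, to a noisy threshold. It stores only that threshold and a counter.
\end{theorem}

\begin{theorem}[CountSketch, \cite{CCF04}]\label{thm:cs}
For each $k\ge1$ there is a linear sketch of $O(k\log^2n)$ bits that, for a fixed $y\in\Z^n$ with polynomially bounded entries, with high probability gives estimates satisfying $\|\widehat y-y\|_\infty\le\|y_{-k}\|_2/\sqrt k$. Here $y_{-k}$ is $y$ with its $k$ largest entries in magnitude removed. Always, $\|\widehat y\|_\infty\le\|y\|_1$.
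\end{theorem}

\begin{theorem}[Nisan's generator, \cite{Nis92}]\label{thm:nisan}
There is a generator with an $O(\log^2n)$-bit seed that outputs $n$ words of $O(\log n)$ bits, each computable in $O(\log^2n)$ space, with the following property. For any branching program of width $\poly(n)$ that reads the words once in order, the final state is within total variation distance $1/\poly(n)$ of the final state on uniform words.
\end{theorem}

\section{Adaptive Threshold Testing}\label{sec:monitor}
In this section, we build the subroutine that decides when a correction is needed. Its design is due to~\cite{GLL26}. In particular, the reference weights, the hierarchy of sample groups, and the coupled updates are their ideas. We need a form in which only nonzero answers are charged and the memory is bounded, so we give a full proof of a variant with coordinatewise weight updates.

Let $\calD$ be a distribution on a finite set $\Omega$ of seeds, and write $\E\phi$ for the mean of $\phi$ under $\calD$. A \emph{monitor} with parameters $(\eta,K,Q,\beta)$ receives up to $Q$ adaptively chosen functions $\phi:\Omega\to[-1,1]$. It answers each with some $b\in\{-1,0,1\}$, and it stops after $K$ nonzero answers. An answer is \emph{valid} if
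\[b=0\ \text{ and }\ |\E\phi|\le2\eta,\qquad\text{or}\qquad b\ne0\ \text{ and }\ b\,\E\phi\ge\eta.\]
The parameter $\beta$ is the allowed failure probability.

Let $J=\lceil\log_2(16/\eta)\rceil$, and let $\tau$ be a power of two in $[\frac{\eta}{64J},\frac{\eta}{32J}]$. Let $\clip_j$ be the projection onto $I_j=[1-2^{-j},1+2^{-j}]$. Algorithm~\ref{alg:monitor} uses $J$ groups of $N$ seeds, with $N$ chosen below.

\begin{algorithm}[!htb]
\caption{\textsc{Monitor}$(\eta,K,Q,\beta)$}\label{alg:monitor}
\begin{algorithmic}[1]
\State Draw groups $S_1,\ldots,S_J$, each of $N$ independent seeds from $\calD$; set $w_1,\ldots,w_J\equiv1$
\State $\delta\gets\beta\tau/(48J)$, $B_0\gets K$, and $B_j\gets\lceil J4^{-j}\tau^{-2}\rceil$ for $1\le j<J$
\State For $0\le j<J$, start a $(2^{-j-3},\delta)$-private instance $\SV_j$ with cutoff $B_j$
\For{each function $\phi$}
\State Let $\mu_j=\frac1N\sum_{\omega\in S_j}w_j(\omega)\phi(\omega)$ for all $j$\label{ln:mu}
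\For{$j=1,\ldots,J-1$ and $b=\pm1$}
\If{$\SV_j$ answers $\top$ on $b(\mu_{j+1}-\mu_j)-5\tau$}
\State $w_j\gets\clip_j(w_j+b\tau\phi)$ and $w_{j+1}\gets\clip_{j+1}(w_{j+1}-b\tau\phi/4)$
\State Abort if $\SV_j$ has reached its cutoff; otherwise go to line~\ref{ln:mu}
\EndIf
\EndFor
\State Answer the first $b\in\{1,-1\}$ for which $\SV_0$ answers $\top$ on $b\mu_1-3\eta/2$, or $0$ if neither
\EndFor
\end{algorithmic}
\end{algorithm}

Each $w_j$ is a function on all of $\Omega$, determined by the submitted functions and the sparse vector answers. Only its values on $S_j$ are stored. We first show that a privately used sample has a mild reweighting that is accurate for all submitted functions.

\begin{lemma}[Reference weights, after \cite{GLL26}]\label{lem:ref}
Let $\omega_1,\ldots,\omega_N$ be independent draws from $\calD$. Let $\pi$ be the output of a $(\kappa,\delta')$-private algorithm on them, where $\kappa\le1/2$. Suppose $\pi$ has finite range and determines at most $Q$ functions $\Omega\to[-1,1]$. Except with probability $2Qe^{-N\tau^2/32}+4\delta'/\tau$, there is $r\in[e^{-\kappa},e^\kappa]^N$ such that $|\frac1N\sum_kr_k\phi(\omega_k)-\E\phi|\le\tau$ for each of these functions $\phi$.
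\end{lemma}
\begin{proof}
Let $P_k$ be the law of $\omega_k$ given $\pi$ and $\omega_{<k}$. Let $r_k(\omega)$ be $\calD(\omega)/P_k(\omega)$ clipped to $[e^{-\kappa},e^\kappa]$, with value $e^\kappa$ if $P_k(\omega)=0$. We take $r_k=r_k(\omega_k)$. The error due to clipping is
\[D_k:=\sum_\omega|r_k(\omega)P_k(\omega)-\calD(\omega)|=\sum_\omega\Big[(\calD(\omega)-e^\kappa P_k(\omega))_++(e^{-\kappa}P_k(\omega)-\calD(\omega))_+\Big].\]
Fix $\omega_{<k}$. Let $a(\cdot)$ be the law of $\pi$, and let $a(\cdot\mid\omega)$ be its law given also $\omega_k=\omega$. By averaging, these two laws satisfy the privacy inequality in both directions. Since $a(\pi)P_k(\omega)=\calD(\omega)a(\pi\mid\omega)$, we get
\[\E[D_k\mid\omega_{<k}]=\sum_\omega\calD(\omega)\sum_\pi\Big[(a(\pi)-e^\kappa a(\pi\mid\omega))_++(e^{-\kappa}a(\pi\mid\omega)-a(\pi))_+\Big]\le2\delta'.\]
By Markov's inequality, $\frac1N\sum_kD_k\le\tau/2$ except with probability $4\delta'/\tau$.

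Now condition on $\pi$, which fixes the functions. The variable $r_k\phi(\omega_k)$ lies in $[-2,2]$, and its mean given $\omega_{<k}$ is within $D_k$ of $\E\phi$. By the Azuma--Hoeffding inequality, the average of these variables is within $\tau/2$ of the average of their conditional means, except with probability $2e^{-N\tau^2/32}$. A union bound over the functions completes the proof.
\end{proof}

The reference weights give a potential that bounds the number of weight updates.

\begin{theorem}\label{thm:monitor}
For $\eta,\beta\in(0,1/2)$, Algorithm~\ref{alg:monitor} can be run with
\[\left(\frac1{\eta^2}+\frac{\sqrt K}{\eta}\right)\polylog\frac{KQ}{\eta\beta}\]
seeds so that, with probability $1-\beta$, it never aborts and all its answers are valid. It evaluates the functions only on its seeds. If their values have $d$ bits, it stores $O(d+\log\frac{KQ}{\eta\beta})$ additional bits per seed.
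\end{theorem}
\begin{proof}
Fix the coins of the analyst. Every sparse vector query has sensitivity at most $3/N$, and each instance receives at most $2(Q+\sum_jB_j)$ queries. Since $2^J\tau\le1$, we have $2^j\sqrt{B_j}\le\sqrt{2J}/\tau$ for $j\ge1$. By Theorem~\ref{thm:sv}, some $N=(\tau^{-2}+\sqrt K/\tau)\polylog\frac{KQ}{\eta\beta}$ makes all instances accurate with $\xi=\tau$, except with total probability $\beta/2$. We also take $N\ge32\tau^{-2}\ln(8JQ/\beta)$.

\emph{Privacy.} Let $\pi$ be the sequence of all sparse vector answers. It determines the submitted functions. Fix all groups other than $S_j$. The group $S_j$ is read only by $\SV_{j-1}$ and, if $j<J$, by $\SV_j$. Give each of them its own copy of $S_j$, and change one seed first in one copy and then in the other, as in~\cite{VW21}. In each step, everything outside the affected instance is an adaptive analyst for it. Hence $\pi$ is $(2^{-j-1},3\delta)$-private as a function of $S_j$.

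Write $\langle\cdot,\cdot\rangle_j$ and $\|\cdot\|_j$ for the inner product and norm given by averaging over the $N$ positions of $S_j$. By Lemma~\ref{lem:ref}, except with total probability $\beta/2$, there are vectors $r^j\in I_j^N$ with $|\langle r^j,\phi\rangle_j-\E\phi|\le\tau$ for all $j$ and all submitted $\phi$. Assume this event and the accuracy of all instances.

\emph{No abort.} Let $\Psi=\sum_j4^j\|w_j-r^j\|_j^2$. Initially $\Psi\le J$. A $\top$ from $\SV_j$ with $j\ge1$ implies $b(\mu_{j+1}-\mu_j)\ge4\tau$. Clipping does not increase distances to the reference weights, so the resulting update changes $\Psi$ by at most
\begin{align*}
&4^j\Big(2b\tau\langle w_j-r^j,\phi\rangle_j+\tau^2\Big)+4^{j+1}\Big(-\frac{b\tau}2\langle w_{j+1}-r^{j+1},\phi\rangle_{j+1}+\frac{\tau^2}{16}\Big)\\
&\qquad\le4^j\Big(-2\tau b(\mu_{j+1}-\mu_j)+4\tau^2+\frac54\tau^2\Big)\le-2\cdot4^j\tau^2.
\end{align*}
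Thus $\SV_j$ answers $\top$ at most $J4^{-j}\tau^{-2}/2<B_j$ times.

\emph{Validity.} When $\SV_0$ is consulted, $|\mu_{j+1}-\mu_j|\le6\tau$ for all $j<J$. Both $w_J$ and $r^J$ take values in $I_J$, so $|\mu_J-\E\phi|\le2^{1-J}+\tau\le\eta/8+\tau$. Therefore $|\mu_1-\E\phi|+\tau\le6J\tau+\eta/8\le\eta/2$. An answer $b\ne0$ implies $b\mu_1\ge3\eta/2-\tau$, and the answer $0$ implies $|\mu_1|\le3\eta/2+\tau$. Both are valid.

\emph{Memory.} The weights are exact binary fractions with $O(d+\log(1/\tau))$ bits. Laplace noise has bounded density, so generating it to $O(\log\frac{KQ}{\eta\beta})$ bits changes no comparison, except with probability $\beta$. Rescaling $\beta$ gives the claim.
\end{proof}

\section{Adversarially Robust Tracking of Phases}\label{sec:track}
In this section, we give the algorithm behind both parts of Theorem~\ref{thm:main}. It robustly evaluates the following kind of expectation.

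\begin{definition}[Phase summary]
A \emph{phase summary} consists of a distribution on a finite set $\Omega$ and, for each $\omega\in\Omega$, a complex number $c_\omega$ with $|c_\omega|\le1$ and a map $\chi_\omega$ from $\Z^n$ to the unit circle with $\chi_\omega(0)=1$. Its \emph{value} on vectors $y_1,\ldots,y_H$ is
\[V(y_1,\ldots,y_H)=\E_\omega\Real\Big[c_\omega\prod_{i=1}^H\chi_\omega(y_i)\Big].\]
It has \emph{space $S$} if, in $S$ bits and polynomial time, one can draw and store $\omega$, compute $c_\omega$, and compute $\chi_\omega(y)$ in one pass over a stream with sum $y$, all to precision $1/\poly(n)$.
\end{definition}

Note that $V$ is a deterministic function. Any bound on $V$ that holds for all inputs therefore holds for adaptively chosen inputs.

Algorithm~\ref{alg:track} keeps a function $z_i$ from $\Omega$ to the unit disk for each level $0\le i\le H$. It is the guess of level $i$ for $c_\omega\prod_{j>i}\chi_\omega(y_j(t))$, the part of the product that predates the current level-$i$ block. At query $t$, define
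\[P_i(\omega)=\prod_{j=1}^i\chi_\omega(y_j(t)),\qquad u_i=z_iP_i,\]
with $P_0\equiv1$. The analysis treats these as functions on all of $\Omega$. The algorithm stores them only on the seeds of its monitors.

\begin{algorithm}[!htb]
\caption{\textsc{Track}: robust evaluation of a phase summary to accuracy $\alpha$}\label{alg:track}
\begin{algorithmic}[1]
\State $\eta\gets\alpha/(5H)$, $K\gets\lceil\eta^{-2}\rceil$, $Q\gets T+(T+1)HK$, $\beta\gets1/\poly(n)$
\State $z_H(\omega)\gets c_\omega$, and $z_i\gets0$ for $i<H$
\State Start independent monitors $\calM_1,\ldots,\calM_H$ with parameters $(\eta,K,Q,\beta)$
\For{each query $t=1,2,\ldots$}
\For{each $i\ge0$ such that $2^i$ divides $t$}
\State $z_i\gets0$; if $i\ge1$, replace $\calM_i$ by a fresh monitor
\EndFor
\For{$i=1,\ldots,H$}\label{ln:scan}
\State Let $b$ be the answer of $\calM_i$ on $\phi_i=\frac12\Real(u_i-u_{i-1})$
\If{$b\ne0$}\Comment{a correction by level $i$}
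\State $z_j\gets\Pi(z_j+b\eta\overline{P_j})$ for \emph{all} $j<i$, and restart the loop at line~\ref{ln:scan}
\EndIf
\EndFor
\State Output $u_0$
\EndFor
\end{algorithmic}
\end{algorithm}

The algorithm halts if a monitor stops or aborts. Since $\Pi$ commutes with rotations, a correction replaces $u_j$ by $\Pi(u_j+b\eta)$ for all $j<i$. In particular $u_0$, which is reset to zero at each query, is always a real number that does not depend on $\omega$. We first check that the monitors are used legitimately.

\begin{lemma}\label{lem:valid}
With high probability, no monitor aborts and all answers of all monitors are valid.
\end{lemma}
\begin{proof}
Give each monitor instance its own coins. Single out one instance, and fix the coins of all other instances and of the adversary. The functions $z_i$ and $P_i$ are determined by the updates, the query times, and the answers of the monitors. So the chosen instance affects the rest of the execution only through its answers, and each function submitted to it is determined by its earlier answers. There are at most $(T+1)H$ instances, each giving at most $K$ nonzero answers, so no instance receives more than $Q$ functions. Theorem~\ref{thm:monitor} and a union bound prove the claim.
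\end{proof}

The next lemma is the main step. It bounds the corrections by one level, regardless of how often the older levels intervene.

\begin{lemma}\label{lem:corrections}
As long as all answers are valid, each monitor gives at most $2/(3\eta^2)<K$ nonzero answers.
\end{lemma}
\begin{proof}
An instance of $\calM_i$ lives for one level-$i$ block, and so for at most two level-$(i-1)$ blocks. Fix one of these, and let
\[\Phi=\E_\omega|u_i-u_{i-1}|^2=\E_\omega\big|z_i(\omega)\chi_\omega(y_i(t))-z_{i-1}(\omega)\big|^2,\]
where the equality uses $|P_{i-1}|=1$. At the start of the block, $z_{i-1}=0$ and so $\Phi\le1$. For the rest of the block, $y_i(t)$ is constant and neither $z_i$ nor $z_{i-1}$ is reset. Hence only corrections can change $\Phi$. There are three cases.

A correction by a level below $i$ changes neither $u_i$ nor $u_{i-1}$.

A correction by a level above $i$ applies the same $1$-Lipschitz map to $u_i(\omega)$ and $u_{i-1}(\omega)$ for each $\omega$. It does not increase $\Phi$.

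A correction by level $i$ changes $u_{i-1}$ but not $u_i$. Since $|u_i|\le1$, we have pointwise
\[|u_i-\Pi(u_{i-1}+b\eta)|^2\le|u_i-u_{i-1}-b\eta|^2=|u_i-u_{i-1}|^2-4\eta b\phi_i+\eta^2.\]
Validity gives $b\,\E\phi_i\ge\eta$, so $\Phi$ falls by at least $3\eta^2$. As $\Phi\ge0$, this case occurs at most $1/(3\eta^2)$ times in the block.
\end{proof}

It remains to bound the error and the space.

\begin{theorem}\label{thm:track}
Fix a phase summary with space $S$, and let $1/\poly(n)\le\alpha<1$. Against adaptive updates and adaptively timed queries, with high probability \textsc{Track} answers every query $t$ within $\alpha$ of $V(y_1(t),\ldots,y_H(t))$. It uses $\tO(S/\alpha^2)$ bits and polynomial time.
\end{theorem}
\begin{proof}
By Lemmas~\ref{lem:valid} and~\ref{lem:corrections}, with high probability the algorithm never halts early and all answers are valid. When it outputs, every monitor has just answered $0$. Since $z_H$ never changes, $\E\Real u_H=V(y_1(t),\ldots,y_H(t))$, and
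\[|\E\Real u_H-u_0|\le\sum_{i=1}^H2|\E\phi_i|\le4H\eta=\frac45\alpha.\]

Consider a seed $\omega$ of $\calM_i$, which was drawn at query $t_i$. For $j\le i$, the piece $y_j(t)$ consists of updates that arrive after query $t_j\ge t_i$. For each such $j$, we run the one-pass procedure for $\chi_\omega$ from query $t_j$ to query $t_j+2^{j-1}$ and keep the result until the level-$j$ block ends. This gives $P_i(\omega)$ and $P_{i-1}(\omega)$ in $O(HS)$ bits. The values $z_i(\omega)$ and $z_{i-1}(\omega)$ are known when $\omega$ is drawn, since each is $0$ or $c_\omega$. Updating them needs only the sign $b$ and these two products. There are $H$ live monitors with $\tO(\eta^{-2}+\sqrt K/\eta)=\tO(\alpha^{-2})$ seeds each, which gives the space bound. The time bound follows from $Q=\poly(n)$.

Finally, each stored value undergoes $\poly(n)$ operations that are $1$-Lipschitz. Thus $O(\log n)$ bits keep it within any desired $1/\poly(n)$ of its exact value for the same history. The rounded $\phi_i$ is still determined by the seed and the history, so Lemma~\ref{lem:valid} applies to it. The constant slack in Lemma~\ref{lem:corrections} and in the error bound absorbs the rounding.
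\end{proof}

\section{Oblivious Phase Summaries for Frequency Moments}\label{sec:summaries}
In this section, we construct phase summaries whose value determines $F_p$ up to additive error $\eps R$, for a given scale $1\le R\le\poly(n)$. No adversary is involved here. We begin with small moments.

\begin{lemma}\label{lem:small}
For $p\in[0,2]$, there is a phase summary with space $\polylog(n)$ such that
\[\big|V(y_1,\ldots,y_H)-e^{-F_p(x)/R}\big|\le\eps/10\]
whenever $x=\sum_iy_i$ satisfies $\|x\|_1\le U$.
\end{lemma}
\begin{proof}
Let $M=\poly(n)$ be a power of two with $M\ge200U/\eps$. Set $c_\omega=1$ and $\chi_\omega(y)=\ee(\langle a,y\rangle/M)$ for a random $a\in\Z_M^n$. Then $\prod_i\chi_\omega(y_i)=\chi_\omega(x)$. Suppose first that the entries of $a$ are independent.

For $p>0$, let $\xi_j$ be independent symmetric $p$-stable variables with characteristic function $e^{-|\theta|^p}$. Let $a_j$ be an integer within $1$ of $M\xi_j/(2\pi R^{1/p})$, reduced modulo $M$. Then $\chi_\omega(x)$ is within $2\pi U/M\le\eps/20$ of $\exp(\sqrt{-1}\langle\xi,x\rangle/R^{1/p})$, whose mean is $e^{-F_p(x)/R}$.

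For $p=0$, let $a_j=0$ with probability $e^{-1/R}$, and otherwise let $a_j$ be uniform in $\Z_M$. Since $|x_j|<M$, the mean of $\ee(a_jx_j/M)$ is $e^{-1/R}$ if $x_j\ne0$ and is $1$ otherwise. So the mean of $\chi_\omega(x)$ is $e^{-F_0(x)/R}$.

As in~\cite{Ind06,KNW10a}, each $a_j$ can be generated from $O(\log n)$ random bits, with error probability $1/\poly(n)$. For a fixed $x$, a branching program of width $M$ reads these words in order and computes $\langle a,x\rangle\bmod M$. We let $\omega$ be the seed in Theorem~\ref{thm:nisan}. These two changes move the mean by at most $\eps/20$ for every $x$.
\end{proof}

Now let $p>2$. Let $\rho$ be the least power of two with $\rho^p\ge R$. For a sufficiently large constant $C=C(p)$, put
\[L=\lceil CH/\eps\rceil,\qquad\lambda=L^2\rho,\qquad\gamma=L^{-3p-1}.\]
Algorithm~\ref{alg:large} maps a vector to a single integer. We will apply it to all $H$ pieces with the same randomness.

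\begin{algorithm}[!htb]
\caption{The integer summary $Z(y)$ for $p>2$}\label{alg:large}
\begin{algorithmic}[1]
\State Let $M$ be the least power of two with $M\ge n/\gamma$
\State Draw pairwise independent $v_1,\ldots,v_n$, uniform on $\{1/M,2/M,\ldots,1\}$
\State Let $d_j=v_j^{-1/p}$, and let $\tilde d_j$ be an integer within $1$ of $d_j$
\State Apply CountSketch with $k=\lceil Cn^{1-2/p}/\gamma\rceil$ to $g=(\tilde d_jy_j)_j$, obtaining estimates $\widehat g_j$
\State Return $Z(y)=\sum_j\operatorname{round}(\widehat g_j/\lambda)$, rounding each term to the nearest integer
\end{algorithmic}
\end{algorithm}

We show that a tail probability of the sum of these integers is proportional to the moment.

\begin{lemma}\label{lem:tail}
Suppose $\|y_i\|_p\le2\rho$ for all $i$, and $x=\sum_{i=1}^Hy_i$ has $\|x\|_p\le\rho$. Let $\Sigma=\sum_iZ(y_i)$. Then
\[\big|(L\lambda)^p\Pr[|\Sigma|>L]-F_p(x)\big|\le\eps R/2.\]
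\end{lemma}
\begin{proof}
\emph{Accuracy of the sketches.} We have $\E d_j^2\le\int_0^1v^{-2/p}\,dv=\frac p{p-2}$ and $\tilde d_j\le2d_j$. H\"older's inequality gives $\|y_i\|_2^2\le4n^{1-2/p}\rho^2$. So the scaled vector $g_i$ of the $i$-th piece has $\E\|g_i\|_2^2\le\frac{16p}{p-2}n^{1-2/p}\rho^2\le\gamma k\rho^2$. Apply Markov's inequality, and Theorem~\ref{thm:cs} with failure probability $\gamma$. Except with probability $2H\gamma$,
\begin{equation}\label{eq:cs}
|\widehat g_{i,j}-d_jy_{i,j}|\le\rho+|y_{i,j}|\le3\rho\le\lambda/4\qquad\text{for all }i,j.
\end{equation}

\emph{Isolation.} Call a coordinate $j$ \emph{active} if $d_j|y_{i,j}|\ge\lambda/4$ for some $i$. This depends only on $v_j$. The expected number of active coordinates is at most $\sum_{i,j}(4|y_{i,j}|/\lambda)^p\le H(8/L^2)^p$. By pairwise independence, two or more are active with probability at most $64^pH^2L^{-4p}$. This is $O(H\gamma)$ because $H\le L$ and $p>2$. So, except with probability $O(H\gamma)$, \eqref{eq:cs} holds and at most one coordinate is active.

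Let $X=\max_jd_j|x_j|/\lambda$. We claim that on this event,
\begin{equation}\label{eq:max}
\big||\Sigma|-X\big|\le H.
\end{equation}
An inactive $j$ has $|\widehat g_{i,j}|<\lambda/2$ for all $i$, so it contributes nothing to $\Sigma$. It also has $d_j|x_j|/\lambda<H/4$. This proves \eqref{eq:max} if no coordinate is active. If $j$ is the only active coordinate, each $Z(y_i)$ is within $3/4$ of $d_jy_{i,j}/\lambda$. Then $|\Sigma|$ is within $3H/4$ of $d_j|x_j|/\lambda$, which in turn is within $H/4$ of $X$.

\emph{The tail of $X$.} Let $\ell\in[L/2,2L]$. The events $d_j|x_j|\ge\ell\lambda$ are pairwise independent. Their probabilities equal $(|x_j|/(\ell\lambda))^p$ up to $1/M$ each, and sum to $O(L^{-3p})$. The first two Bonferroni inequalities give
\[\Pr[X\ge\ell]=\frac{F_p(x)}{(\ell\lambda)^p}\pm O\Big(\frac nM+L^{-6p}\Big)=\frac{F_p(x)}{(\ell\lambda)^p}\pm O(\gamma).\]
By \eqref{eq:max},
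\[\Pr[X\ge L+2H]-O(H\gamma)\le\Pr[|\Sigma|>L]\le\Pr[X\ge L-H]+O(H\gamma).\]
Multiply by $(L\lambda)^p=L^{3p}\rho^p$. Both sides become $F_p(x)\pm O(H/L)\rho^p$. Since $\rho^p\le2^pR$, the error is at most $\eps R/2$ for large enough $C$.
\end{proof}

A Fourier expansion turns this tail probability into the value of a phase summary.

\begin{lemma}\label{lem:large}
For $p>2$, there is a phase summary with space $\tO(n^{1-2/p}L^{3p+1})$ such that, for vectors as in Lemma~\ref{lem:tail} with $\|y_i\|_1\le U$,
\[\big|(L\lambda)^p\big(1-(2L+1)V(y_1,\ldots,y_H)\big)-F_p(x)\big|\le\eps R/2.\]
\end{lemma}
\begin{proof}
We always have $Z(0)=0$, and $|Z(y)|\le\poly(n)$ when $\|y\|_1\le U$. Choose a power of two $M'=\poly(n)$ that exceeds every possible value of $|\Sigma|+L$. The seed consists of the hash functions of Algorithm~\ref{alg:large} and an independent uniform $r\in\Z_{M'}$. Define
\[\chi_\omega(y)=\ee\big(rZ(y)/M'\big),\qquad c_\omega=\frac1{2L+1}\sum_{\ell=-L}^L\ee(-r\ell/M').\]
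Since $|\Sigma-\ell|<M'$, the mean over $r$ of $\ee(r(\Sigma-\ell)/M')$ is $1$ if $\Sigma=\ell$ and $0$ otherwise. Thus $(2L+1)V=\Pr[|\Sigma|\le L]$, and Lemma~\ref{lem:tail} applies. The space is dominated by CountSketch, as $Z(y)$ can be accumulated one coordinate at a time.
\end{proof}

\section{Adversarially Robust \texorpdfstring{$L_p$}{Lp} Estimation}\label{sec:lp}
In this section, we prove Theorem~\ref{thm:main}. We first combine the previous two sections into an estimator for one scale. Its promise concerns only the times at which it is queried.

\begin{lemma}\label{lem:scale}
For $1\le R\le\poly(n)$, there is an algorithm $\textsc{Est}(R,\eps)$ that receives adaptive updates and at most $m$ adaptively timed queries, with the following guarantee. With high probability, for every $t$ such that $F_p(x^{(1)}),\ldots,F_p(x^{(t)})\le R$, its $t$-th answer is within $\eps R$ of $F_p(x^{(t)})$. It uses $\tO(\eps^{-2})$ bits if $p\le2$, and $\tO(n^{1-2/p}\eps^{-9p-5})$ bits if $p>2$.
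\end{lemma}
\begin{proof}
For $p\le2$, run \textsc{Track} on the summary of Lemma~\ref{lem:small} with $\alpha=\eps/10$. Clip its output to $[1/e,1]$, call the result $\widehat V$, and return $-R\ln\widehat V$. Under the promise, $e^{-F_p(x^{(t)})/R}$ lies in $[1/e,1]$, so $\widehat V$ is within $\eps/5$ of it. The logarithm is $e$-Lipschitz on this interval, so the error is at most $\eps R$.

For $p>2$, run \textsc{Track} on the summary of Lemma~\ref{lem:large} with
\[\alpha=\frac{\eps R}{2(2L+1)(L\lambda)^p}=\Theta(\eps L^{-3p-1}).\]
Given its output $\widehat V$, return $(L\lambda)^p(1-(2L+1)\widehat V)$. By \eqref{eq:dyadic}, each $y_i(t)$ is a difference of two of the vectors $x^{(0)},\ldots,x^{(t)}$. Under the promise these have norm at most $\rho$, so $\|y_i(t)\|_p\le2\rho$. Lemma~\ref{lem:large} and Theorem~\ref{thm:track} each contribute error at most $\eps R/2$.

In both cases the space is $\tO(S/\alpha^2)$ by Theorem~\ref{thm:track}, and $L=\tO(1/\eps)$.
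\end{proof}

In Algorithm~\ref{alg:lp}, each estimator enforces the promise of the next one.

\begin{algorithm}[!htb]
\caption{Adversarially robust $F_p$ estimation}\label{alg:lp}
\begin{algorithmic}[1]
\State Let $R_{\max}$ be the least power of two with $R_{\max}\ge U^{\max(1,p)}$
\State Start an independent copy $E_R$ of $\textsc{Est}(R,\eps/8)$ for each $R\in\{1,2,4,\ldots,R_{\max}\}$
\For{each update}
\State Send the update to every $E_R$
\For{$R=R_{\max},R_{\max}/2,\ldots,1$}
\State Query $E_R$; if its answer exceeds $3R/8$, output that answer and go to the next update
\EndFor
\State Output $0$
\EndFor
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
From the viewpoint of $E_R$, the adversary and the other copies together form an adaptive source of updates and queries. So with high probability, the guarantee of Lemma~\ref{lem:scale} holds for all $O(\log n)$ copies. Assume that it does.

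We show by induction over all queries, in the order they are made, that $F_p(x)\le R$ whenever $E_R$ is queried. This always holds for $R_{\max}$. If it has held up to and including the current query to $E_R$, then the answer $\widehat F$ has error at most $\eps R/8$. The algorithm goes on to $R/2$ only if $\widehat F\le3R/8$, and in that case $F_p(x)\le R/2$. This completes the induction.

If the algorithm outputs $\widehat F>3R/8$, then $F_p(x)\ge R/4$, and the error is at most $\eps R/8\le\eps F_p(x)$. If it outputs $0$, then $F_p(x)\le1/2$, and so the integer vector $x$ is zero. The space is $O(\log n)$ times that of Lemma~\ref{lem:scale}.
\end{proof}

\section{Adversarially Robust \texorpdfstring{$L_p$}{Lp}-Heavy Hitters}\label{sec:hh}
In this section, we prove Theorem~\ref{thm:hh}. The idea is again to cut the stream only at times when the norm is comparable to its current value. Each piece can then be handled by an ordinary CountSketch.

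\begin{proof}[Proof of Theorem~\ref{thm:hh}]
Run Theorem~\ref{thm:main} with a constant accuracy, small enough that its output $\widehat F$ is within a factor $1\pm\frac12$ of $F_p(x)$ and $\widehat F^{1/p}$ is within a factor $1\pm\frac1{10}$ of $\|x\|_p$. If $\widehat F=0$, report the empty list. Otherwise, label the current time with the least power of two $R\ge2\widehat F$, so that $F_p(x)\le R\le6F_p(x)$.

For each of the $O(\log n)$ labels, keep a separate subroutine that is queried exactly at the times with that label. For each level $i\ge1$ and each level-$i$ block, it starts a fresh CountSketch with parameter $k$ at query $t_i$. It freezes this sketch at query $t_i+2^{i-1}$ and discards it when the block ends. The sketch is not read before it is frozen, so the vector it summarizes is independent of its coins. Hence with high probability, all these sketches satisfy Theorem~\ref{thm:cs}. At query $t$, the subroutine adds the estimates from its frozen sketches. By \eqref{eq:dyadic}, this gives an estimate $\widehat x$ of the current vector $x$.

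Each piece $y=y_i(t)$ is a difference of two vectors of moment at most $R$, so $\|y\|_p=O(\|x\|_p)$. For $p\le2$, every entry of $y_{-k}$ has magnitude at most $k^{-1/p}\|y\|_p$, which gives $\|y_{-k}\|_2/\sqrt k\le k^{-1/p}\|y\|_p$. For $p>2$, we have $\|y\|_2\le n^{1/2-1/p}\|y\|_p$. So $k=O((H/\eps)^p)$ in the first case, and $k=O(n^{1-2/p}(H/\eps)^2)$ in the second, make the error of each piece at most $\eps\|x\|_p/(10H)$. Then $\|\widehat x-x\|_\infty\le\eps\|x\|_p/10$.

Report each $j$ with $|\widehat x_j|\ge\frac34\eps\widehat F^{1/p}$. This threshold lies between $0.675\,\eps\|x\|_p$ and $0.825\,\eps\|x\|_p$, so the list is correct. Only $O(H\log n)$ sketches are alive at a time, which gives the space bound.
\end{proof}

\section{Adversarially Robust Simulation of Linear Sketches}\label{sec:general}
In this section, we prove Theorem~\ref{thm:general}. Fix a sketch as in Definition~\ref{def:sketch}. We first give a subroutine whose $t$-th query names a threshold $\theta_t$ and asks for the probability
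\[\E_\omega\,g_t(\omega,A_\omega x^{(t)}),\qquad\text{where }g_t(\omega,\sigma)=\mathbf 1[\Dec_\omega(\sigma)\le\theta_t].\]

Each level $0\le i<H$ keeps a list $\calL_i$ of corrections $(t',b)$, where $t'$ is a query number and $b=\pm1$. At query $t$, the list defines for each seed a distribution on $G$,
\begin{equation}\label{eq:mw}
\nu_i^\omega(\sigma)\ \propto\ \exp\Big(\eta\sum_{(t',b)\in\calL_i}b\cdot g_{t'}\big(\omega,\ \sigma-A_\omega(x^{(t)}-x^{(t')})\big)\Big).
\end{equation}
This is the guess of level $i$ for the state $A_\omega x^{(t)}$. Let $\nu_H^\omega$ be the point mass at $A_\omega x^{(t)}$. For all $0\le i\le H$, let
\[h_i(\omega)=\sum_{\sigma\in G}\nu_i^\omega(\sigma)\,g_t(\omega,\sigma).\]

To \emph{restart} level $i$ is to empty $\calL_i$ and, if $i\ge1$, to replace its monitor $\calM_i$ by a fresh one. The restarts of a level divide the execution into its \emph{epochs}. Multiplicative updates need not be contractions, so here we restart the younger levels after a correction, as in~\cite{GLW26a}.

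\begin{algorithm}[!htb]
\caption{Robust threshold queries to a linear sketch}\label{alg:general}
\begin{algorithmic}[1]
\State $\eta\gets1/(25H)$, $K\gets\lceil s/\eta^2\rceil$, $Q\gets T+H(K+2)^{H+2}$, $\beta\gets1/(Q\cdot\poly(n))$
\State Start with empty lists, and monitors $\calM_1,\ldots,\calM_H$ with parameters $(\eta,(K+2)^2,Q,\beta)$
\For{each query $t=1,2,\ldots$}
\State Restart every level $i\ge0$ such that $2^i$ divides $t$
\For{$i=1,\ldots,H$}\label{ln:gscan}
\State Let $b$ be the answer of $\calM_i$ on $h_i-h_{i-1}$
\If{$b\ne0$}
\State Append $(t,b)$ to $\calL_{i-1}$, and halt if it now has more than $K$ entries
\State Restart all levels $j\le i-2$, and begin the loop at line~\ref{ln:gscan} again
\EndIf
\EndFor
\State Output $\E_\omega h_0(\omega)$
\EndFor
\end{algorithmic}
\end{algorithm}

We first check that the monitors stay within their budgets.

\begin{lemma}\label{lem:epochs}
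Each monitor in Algorithm~\ref{alg:general} gives fewer than $(K+2)^2$ nonzero answers. With high probability, no monitor aborts and all answers are valid.
\end{lemma}
\begin{proof}
Whenever level $i$ restarts, so does level $i-1$. Level $i-1$ restarts without level $i$ in two situations. Either $t$ is an odd multiple of $2^{i-1}$, which happens at most once in an epoch of level $i$, or an entry was appended to $\calL_i$, which causes at most $K$ restarts in that epoch. So an epoch of level $i$ contains at most $K+2$ epochs of level $i-1$. In each of them, $\calM_i$ gives at most $K+1$ nonzero answers. This proves the first claim.

Level $H$ has one epoch, so every level has at most $(K+2)^H$ epochs. Hence there are at most $Q$ monitor instances, and each receives at most $Q$ functions. The functions $h_i$ are determined by the updates, the queries, and the answers of the monitors. Number the instances in order of creation. The argument of Lemma~\ref{lem:valid} then applies to each of them, and a union bound proves the second claim.
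\end{proof}

Next, we show that the lists never overflow and that the outputs are accurate.

\begin{lemma}\label{lem:gcorrect}
With high probability, Algorithm~\ref{alg:general} answers every query $t$ within $0.08$ of $\E_\omega g_t(\omega,A_\omega x^{(t)})$.
\end{lemma}
\begin{proof}
Assume the event of Lemma~\ref{lem:epochs}. Fix an epoch of level $i-1$, and let
\[\Phi=\E_\omega\KL(\nu_i^\omega\,\|\,\nu_{i-1}^\omega).\]
At the start of the epoch, $\nu_{i-1}^\omega$ is uniform, so $\Phi\le\ln|G|\le s\ln2$. If $i<H$, the list $\calL_i$ is fixed during the epoch, because any change to it restarts level $i-1$. When the frequency vector changes by $y$, both $\nu_i^\omega$ and $\nu_{i-1}^\omega$ are translated by $A_\omega y$, and $\Phi$ is unchanged.

Appending $(t,b)$ to $\calL_{i-1}$ multiplies $\nu_{i-1}^\omega(\sigma)$ by $e^{\eta bg_t(\omega,\sigma)}$ and renormalizes. For each $\omega$, the relative entropy changes by
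\[-\eta b\,h_i(\omega)+\ln\sum_\sigma\nu_{i-1}^\omega(\sigma)e^{\eta bg_t(\omega,\sigma)}\le-\eta b\big(h_i(\omega)-h_{i-1}(\omega)\big)+\frac{\eta^2}8,\]
using Hoeffding's lemma. By validity, $\Phi$ falls by at least $7\eta^2/8$. So the list has at most $\frac{8\ln2}7\cdot s/\eta^2<0.8K$ entries, and the algorithm never halts early.

When it outputs, all monitors have just answered $0$. Hence $|\E h_H-\E h_0|\le2H\eta=0.08$, and $\E h_H$ is the desired probability.
\end{proof}

We then bound the space.

\begin{lemma}\label{lem:gspace}
Algorithm~\ref{alg:general} can be implemented in $\tO(s^3)$ bits, with error at most $0.1$.
\end{lemma}
\begin{proof}
We have $K=\tO(s)$ and $\log(Q/\beta)=\polylog(n)$. By Theorem~\ref{thm:monitor}, each live monitor has $\tO(s)$ seeds. We store each list entry together with its threshold.

Every entry $(t',b)$ of $\calL_i$ or $\calL_{i-1}$ was appended during the life of the current $\calM_i$. For each such entry and each seed $\omega$ of $\calM_i$, we maintain $A_\omega(x-x^{(t')})$, starting from zero when the entry is appended. The seeds of $\calM_H$ also maintain $A_\omega x$. This takes $O(Ks)$ bits per seed and $\tO(s^3)$ bits overall. From these values, we compute $h_i(\omega)$ and $h_{i-1}(\omega)$ by enumerating $G$ in \eqref{eq:mw}.

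Level $0$ restarts at every query, so all entries of $\calL_0$ have $t'=t$. Thus $h_0$ can be evaluated on any seed without access to the stream, and we compute $\E h_0$ by enumerating all seeds.

Each enumeration needs $\tO(s)$ bits of workspace to reach precision $1/\poly(n)$. The rounded functions are still determined by the seed and the history. The slack in the bounds $0.8K$ and $0.08$ absorbs the rounding.
\end{proof}

A binary search now recovers a correct answer.

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Run Algorithm~\ref{alg:general} with $T=m\lceil\log_2W\rceil$. After an update, let $q(\theta)=\Pr_\omega[\Dec_\omega(A_\omega x)\le\theta]$, so that $q(0)=0$ and $q(W)=1$. Start with $a=0$ and $a'=W$. While $a'-a>1$, query $\theta=\lfloor(a+a')/2\rfloor$. Set $a'\gets\theta$ if the answer is at least $1/2$, and $a\gets\theta$ otherwise. Finally, output $a'$.

By Lemmas~\ref{lem:gcorrect} and~\ref{lem:gspace}, with high probability every search maintains $q(a)\le0.6$ and $q(a')\ge0.4$. At the end $a=a'-1$. So each of the events $\Dec_\omega(A_\omega x)\le a'$ and $\Dec_\omega(A_\omega x)\ge a'$ has probability at least $0.4$. Both must intersect the event $\Dec_\omega(A_\omega x)\in I(x)$, which has probability at least $2/3$. Hence $I(x)$ contains a point at most $a'$ and a point at least $a'$. Since $I(x)$ is an interval, it contains $a'$.
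\end{proof}

\end{document}
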